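\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Reg}{\operatorname{Reg}}

\begin{document}
\title[Stochastic Perron's method for adversarial bandits]{Stochastic Perron's method for adversarial bandits: the exact minimax regret}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic minimax pseudo-regret of the $K$-armed bandit problem with rewards in $[0,1]$ and an adaptive adversary. Over $T$ rounds it equals $(1+o(1))h_K\sqrt T/2$ as $T/K\to\infty$, uniformly in $K$, where $h_K$ is the largest zero of the $K$-th Hermite polynomial. This gives $\sqrt T/2$ for two arms and $\sqrt{KT}$ for many arms. The limit is governed by a degenerate Hamilton-Jacobi-Bellman equation, which is solved by the largest zero of a matching polynomial. That zero provides a strategy for the player. The adversary comes from stochastic Perron's method: the supremum of the stochastic sub-solutions is a viscosity super-solution, and comparison shows that the two bounds meet.
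\end{abstract}

\maketitle

\section{Introduction}

Bayraktar and S\^irbu \cite{BS} showed how to identify the value of a stochastic control problem without dynamic programming. They trap the value between two classes of functions defined by sub- and super-martingale inequalities. A local modification shows that the envelopes of these classes are viscosity semi-solutions, and comparison finishes the proof. We apply this method to a problem of online learning, in which the equation appears only in the limit of a long horizon.

In the adversarial bandit problem \cite{ACFS,BC}, a player chooses one of $K$ arms in each of $T$ rounds and sees only the reward of that arm. The minimax pseudo-regret $R(T,K)$ is of order $\sqrt{KT}$ for $T\ge K$. To our knowledge, its leading constant has not been found for any $K\geq2$, nor in the limit of many arms. We have three aims:
\begin{enumerate}
\item to prove that, uniformly in $K\ge2$,
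\begin{equation}\label{eq:main}
R(T,K)=(1+o(1))\,\frac{h_K}{2}\sqrt T\qquad\text{as }T/K\to\infty,
\end{equation}
where $h_K$ is the largest zero of the Hermite polynomial $He_K$ (the one orthogonal for the weight $e^{-x^2/2}$);
\item to give a strategy that attains \eqref{eq:main}, with an explicit error term;
\item to describe all the asymptotic trade-offs between the regrets relative to the individual arms.
\end{enumerate}
For $K=2,3,4$ the constant $h_K/2$ is $\frac12$, $\frac12\sqrt3$ and $\frac12\sqrt{3+\sqrt6}$. It is equivalent to $\sqrt K$ as $K\to\infty$.

The proof rests on two observations.
\begin{enumerate}
\item The limiting equation is nonlinear, but it is solved, for every $K$, by the largest zero of a polynomial that evolves by the backward heat equation.
\item The adversary controls a posterior distribution on the simplex. The value function has unbounded derivatives near every face, which obstructs a direct verification. Perron's method asks only for one good move near one point, and the lattice property of sub-solutions assembles these moves into a strategy.
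\end{enumerate}

We now discuss the closest earlier work. Auer, Cesa-Bianchi, Freund and Schapire \cite{ACFS} proved the lower bound $\frac1{20}\min\{\sqrt{KT},T\}$. Audibert and Bubeck \cite{AB} proved an upper bound of the same order. The best upper bounds we know have leading term $\sqrt{2KT}$, and are due to Zimmert and Lattimore \cite{ZL} and to Lattimore and Szepesv\'ari \cite{LS}. Our upper bound has a leading term below $\sqrt{KT}$, also for oblivious adversaries. Our lower bound uses the adaptivity of the adversary (see Remark \ref{rem:limits}).

When all rewards are observed, the constant is classical for two arms \cite{Cover} and in the limit of many arms \cite{CL}. It is known for a few more small values of $K$; see \cite{BEZ4}, and \cite{DK} for the limiting equation. For bandit feedback, Kobzar and Kohn \cite{KK} analyzed a symmetric two-armed stochastic problem by PDE methods. Bayraktar, Ekren and Zhang \cite{BEZ} derived regret bounds from an equation on a space of measures, for a criterion with the maximum inside the expectation.

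Several ingredients are borrowed. The control of a posterior martingale at the scale $\sqrt T$, and its Legendre dual, come from repeated games with incomplete information \cite{MZ,DM}. The one-step form of our sub-solutions follows S\^irbu's asymptotic version of Perron's method \cite{Sirbu}, and is related to \cite{BaSo}. Our player uses importance weighting and samples from the gradient of a potential, as in \cite{AB}, and treats rarely played arms separately, as in \cite{ZL}. The recursion and the real zeros of matching polynomials are due to Heilmann and Lieb \cite{HL}; we prove the facts we need. A link between bandit potentials and the barrier functions used for extreme eigenvalues appears in \cite{ALO}.

Section \ref{sec:setup} introduces the game and the equation, and solves the equation. Section \ref{sec:sub} treats the adversary and contains the Perron argument. Section \ref{sec:super} treats the player. Section \ref{sec:ver} combines the two by comparison.

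\section{Setup}\label{sec:setup}

Let $K\ge2$ and $[K]=\{1,\dots,K\}$. We subtract $\frac12$ from all rewards, which does not change the regret. In round $s$ the adversary chooses $g_s\in[-\frac12,\frac12]^K$, while the player chooses $I_s\in[K]$ and then observes $g_s(I_s)$. A strategy $\sigma$ of the player gives $I_s$ as a Borel function of a random seed and of the past observations. A strategy $\pi$ of the adversary gives $g_s$ as a Borel function of an independent seed and of $I_1,\dots,I_{s-1}$. For $z\in\R^K$ put
\[
\Reg_k(\sigma,\pi)=\E\sum_{s=1}^T\big(g_s(k)-g_s(I_s)\big),\qquad
W_T(z)=\inf_\sigma\sup_\pi\max_k\big\{z_k+\Reg_k(\sigma,\pi)\big\}.
\]
The minimax pseudo-regret is $R(T,K)=W_T(0)$.

Let $\Delta$ be the probability simplex in $\R^K$, and let $\one=(1,\dots,1)$. For nonempty $S\subset[K]$, let $\Delta_S$ be the face of vectors supported in $S$, and $\Delta_S^\circ$ the set of vectors in $\Delta$ with support exactly $S$. Let $\Xi_S$ be the space of vectors supported in $S$ whose coordinates sum to zero. We write $S-i$ for $S\setminus\{i\}$.

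In what follows $t$ is the time that remains. The player's equation is
\begin{equation}\label{eq:dual}
\Phi_t=\frac18\sum_{k}\frac{\Phi_{kk}}{\Phi_k},\qquad \Phi(0,z)=\max_kz_k,
\end{equation}
where the index $k$ denotes differentiation in $z_k$. The adversary's equation is
\begin{equation}\label{eq:HJB}
v_t=H(p,D^2v)\quad\text{on }(0,1]\times\Delta,\qquad v(0,\cdot)=0,
\end{equation}
with the Hamiltonian
\[
H(p,M)=\sum_{k\in S}\ \sup_{\xi\in\Xi_S}\big\{\xi_k+2p_kM[\xi,\xi]\big\}\in[0,\infty],\qquad p\in\Delta_S^\circ.
\]
Only the restriction of $M$ to $\Xi_S$ enters. The equation is imposed on every face, so there is no boundary condition.

\begin{Definition}
A lower semi-continuous $w:[0,1]\times\Delta\to(-\infty,\infty]$ is a viscosity super-solution of \eqref{eq:HJB} if $w(0,\cdot)\ge0$ and the following holds. Suppose that $t_0>0$, that $\varphi$ is $C^2$ near $(t_0,p_0)$ in $\R\times\R^K$, and that $w-\varphi$ has a finite local minimum at $(t_0,p_0)$ relative to $[0,1]\times\Delta$. Then $\varphi_t(t_0,p_0)\ge H(p_0,D^2\varphi(t_0,p_0))$.
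\end{Definition}

We use two classical facts \cite{Szego}. First,
\[
He_K(x)=\sum_m(-1)^m\frac{K!}{m!\,(K-2m)!\,2^m}\,x^{K-2m}.
\]
Second, the zeros of $He_K$ are the eigenvalues of the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt1,\dots,\sqrt{K-1}$. The second fact gives
\begin{equation}\label{eq:hK}
\sqrt{K-1}\le h_K\le2\sqrt{K-1}.
\end{equation}

A matching of $S$ is a family $\mathcal M$, possibly empty, of disjoint two-element subsets of $S$. For $t>0$ define
\[
Q_S(t,x)=\sum_{\mathcal M}\Big(-\frac t4\Big)^{|\mathcal M|}\prod_{k\in S\setminus\bigcup\mathcal M}x_k,
\qquad q_S(\lambda)=Q_S(t,\lambda\one-z),
\]
with $Q_\emptyset=1$. Then $q_S$ is monic of degree $|S|$. For $i\in S$ we have $\partial_{x_i}Q_S=Q_{S-i}$. Sorting matchings according to the partner of $i$ gives
\begin{equation}\label{eq:rec}
Q_S=x_iQ_{S-i}-\frac t4\sum_{j\in S-i}Q_{S-i-j}.
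\end{equation}
Also $\partial_tQ_S=-\frac14\sum_{\{i,j\}\subset S}Q_{S-i-j}$. Consequently
\begin{equation}\label{eq:q}
q_S'=\sum_{i\in S}q_{S-i},\qquad q_S=(\lambda-z_i)q_{S-i}-\frac t4q_{S-i}',\qquad \partial_tq_S=-\frac18q_S''.
\end{equation}

\begin{Proposition}\label{prop:Phi}\emph{(The explicit solution)}
For nonempty $S$, the zeros of $q_S$ are real and simple. The largest one, $\Phi^S(t,z)$, is smooth on $(0,\infty)\times\R^K$ and depends only on $t$ and $(z_k)_{k\in S}$. Write $\Phi=\Phi^{[K]}$.
\begin{enumerate}
\item[(i)] Let $i\in S$, let $\mu_j$ be the zeros of $q_{S-i}$, and put
\begin{equation}\label{eq:f}
f(\lambda)=\frac{q_S(\lambda)}{q_{S-i}(\lambda)}=\lambda-z_i-\frac t4\sum_j\frac1{\lambda-\mu_j}.
\end{equation}
Then $\Phi^S(t,z+se_i)$ is the only solution of $f(\lambda)=s$ to the right of all the $\mu_j$. In particular $\Phi^S_i=1/f'$ and $\Phi^S_{ii}=-f''/(f')^3$, evaluated at $\lambda=\Phi^S(t,z)$.
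\item[(ii)] If $i\in S$ and $|S|\ge2$, then $\Phi^S>\Phi^{S-i}$, and $\Phi^S\to\Phi^{S-i}$ as $z_i\to-\infty$. Moreover $\Phi^S\ge\max_{k\in S}z_k$.
\item[(iii)] We have $\Phi^S(t,z+c\one)=\Phi^S(t,z)+c$ and $\Phi^S(r^2t,rz)=r\Phi^S(t,z)$ for $r>0$. Moreover $\nabla\Phi^S\in\Delta_S^\circ$ and $\Phi(t,0)=h_K\sqrt t/2$.
\item[(iv)] $\Phi^S_t=\frac18\sum_{k\in S}\Phi^S_{kk}/\Phi^S_k$.
\item[(v)] $D^2\Phi^S[\zeta,\zeta]\ge0$, with equality only if $\zeta$ is constant on $S$.
\end{enumerate}
\end{Proposition}

\begin{proof}\hfill

\noindent\textbf{Step 1.} \emph{The zeros.} We use induction on $|S|$. If $q_{S-i}$ has real simple zeros, then \eqref{eq:q} gives \eqref{eq:f}. The function $f$ increases from $-\infty$ to $+\infty$, with $f'>0$, on each of the $|S|$ intervals cut out by the $\mu_j$. So $q_S$ has exactly one zero in each interval. Smoothness follows from the implicit function theorem.

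The $\mu_j$ do not depend on $z_i$, which gives (i). Part (ii) follows from (i) and from $\Phi^{\{k\}}=z_k$. The two identities in (iii) are inherited from $q_S$. The first of them, with (i), gives $\nabla\Phi^S\in\Delta_S^\circ$. Counting matchings at $z=0$ gives $q_{[K]}(\lambda)=(t/4)^{K/2}He_K(2\lambda/\sqrt t)$, which completes (iii).

\noindent\textbf{Step 2.} \emph{The equation.} Write $q=q_S$ and $r=q_{S-i}$, so that $q=fr$. At $\lambda=\Phi^S$ we have $f=0$, hence $q'=f'r$ and $q''=f''r+2f'r'$. Therefore
\[
\frac{\Phi^S_{ii}}{\Phi^S_i}=-\frac{f''}{(f')^2}=-\frac{q''r}{(q')^2}+\frac{2r'}{q'}.
\]
As $i$ runs over $S$, the polynomials $r$ add up to $q'$. So these expressions add up to $q''/q'$. On the other hand $\Phi^S_t=-\partial_tq/q'=q''/(8q')$ by \eqref{eq:q}. This proves (iv).

\noindent\textbf{Step 3.} \emph{Convexity.} Fix $t$. Let $C_S=\{x:\Phi^S(t,-x)<0\}$ and $C_\emptyset=\R^K$. By (ii), $C_S\subset C_{S-i}$. Since $q_S$ is monic, $Q_S>0$ on $C_S$. Thus $F_{S,i}=Q_S/Q_{S-i}$ is smooth on $C_{S-i}$ and positive on $C_S$. By \eqref{eq:rec},
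\[
F_{S,i}=x_i-\frac t4\sum_{j\in S-i}\frac1{F_{S-i,j}}\qquad\text{on }C_{S-i}.
\]
We claim that $D^2F_{S,i}[\eta,\eta]\le0$ on $C_{S-i}$, with equality only if $\eta$ vanishes on $S-i$. This is trivial for $|S|=1$. For the induction step let $F=F_{S-i,j}$. Then
\[
D^2(1/F)[\eta,\eta]=\frac{2(\nabla F\cdot\eta)^2}{F^3}-\frac{D^2F[\eta,\eta]}{F^2}\ge0 .
\]
Equality forces $\eta=0$ on $S-i-j$, and then $\eta_j=\nabla F\cdot\eta=0$. The claim follows.

The point $\Phi^S(t,z)\one-z$ lies in $C_{S-i}$, and $F_{S,i}$ vanishes there. Differentiate this identity twice in a direction $\zeta$. With $\eta=(\nabla\Phi^S\cdot\zeta)\one-\zeta$ we get
\[
\nabla F_{S,i}\cdot\eta=0,\qquad f'(\Phi^S)\,D^2\Phi^S[\zeta,\zeta]=-D^2F_{S,i}[\eta,\eta]\ge0 .
\]
In the case of equality $\eta$ vanishes on $S-i$, and the first relation gives $\eta_i=0$. Then $\zeta$ is constant on $S$.
\end{proof}

By (ii) and (iii), $0\le\Phi(t,z)-\max_kz_k\le h_K\sqrt t/2$, so $\Phi$ solves \eqref{eq:dual}. Its Legendre transform will solve \eqref{eq:HJB}. For $t>0$ and $p\in\Delta_S$ put
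\[
V^S(t,p)=\inf_z\{\Phi^S(t,z)-p\cdot z\},\qquad V=V^{[K]},\qquad V(0,\cdot)=0.
\]
For $p\in\R^K$, let $p_S$ be $p$ with the coordinates outside $S$ set to zero, and let $|p|_S=\sum_{k\in S}p_k$.

\begin{Proposition}\label{prop:V}\hfill
\begin{enumerate}
\item[(i)] $V(t,p)=\sqrt t\,V(1,p)$ and $0\le V(1,p)\le h_K/2$. The function $V$ is upper semi-continuous.
\item[(ii)] If $p\in\Delta$ and $|p|_S>0$, then $V(t,p)\ge|p|_S\,V^S(t,p_S/|p|_S)$, with equality for $p\in\Delta_S$.
\item[(iii)] $V^S$ is smooth on $(0,\infty)\times\Delta_S^\circ$, and $V^S_t=H(p,D^2V^S)$ there.
\item[(iv)] If $p=\nabla\Phi(t,z)$, then $V(t,p)=\Phi(t,z)-p\cdot z=2t\,\Phi_t(t,z)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Part (i) follows from Proposition \ref{prop:Phi}(ii), (iii), and from the fact that $V(1,\cdot)$ is an infimum of affine functions. Part (iv) follows from convexity and from Euler's relation $\Phi=2t\Phi_t+z\cdot\nabla\Phi$.

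For (ii), let $\hat p=p_S/|p|_S$. Then
\[
\Phi-p\cdot z=|p|_S(\Phi-\hat p\cdot z)+\sum_{k\notin S}p_k(\Phi-z_k)\ge|p|_S(\Phi^S-\hat p\cdot z).
\]
If $p\in\Delta_S$, we obtain equality of the infima by sending the $z_k$ with $k\notin S$ to $-\infty$, one after another.

For (iii), let $p\in\Delta_S^\circ$. The infimum may be taken over $z\in\Xi_S$. On this space $\Phi^S-p\cdot z\ge\max_{k\in S}z_k-p\cdot z$ is coercive, and $A=D^2\Phi^S$ is positive definite. So there is a unique minimizer, it satisfies $\nabla\Phi^S=p$, and it is smooth in $(t,p)$. It follows that $V^S_t=\Phi^S_t$ and $D^2V^S=-A^{-1}$ on $\Xi_S$. Writing $\xi=A\zeta$, we find
\[
\sup_{\xi\in\Xi_S}\{\xi_k+2p_kD^2V^S[\xi,\xi]\}
=\sup_\zeta\{A[e_k,\zeta]-2p_kA[\zeta,\zeta]\}=\frac{A_{kk}}{8p_k}.
\]
Sum over $k\in S$ and use Proposition \ref{prop:Phi}(iv).
\end{proof}

\section{Stochastic sub-solutions}\label{sec:sub}

The adversary secretly draws an arm $k$ from a prior $p\in\Delta$ and tries to make the regret relative to that arm large. A \emph{move} is a matrix $\theta\in[-\frac14,\frac14]^{K\times K}$. It means that, when the secret arm is $k$, the arms $i$ pay independent rewards $\pm\frac12$ with probabilities $\frac12\pm\theta_{ki}$. Put
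\[
\bar\theta_i=\sum_kp_k\theta_{ki},\qquad
r_i=\sum_kp_k\theta_{kk}-\bar\theta_i,\qquad
p^{i,\pm}_k=p_k\,\frac{\frac12\pm\theta_{ki}}{\frac12\pm\bar\theta_i}.
\]
If the player pulls arm $i$, the expected regret in that round is $r_i$. The posterior becomes $p^{i,\pm}\in\Delta$ with probability $\frac12\pm\bar\theta_i$.

\begin{Definition}\label{def:sub}
A continuous $v:[0,1]\times\Delta\to\R$ is a stochastic sub-solution, written $v\in\mathcal V^-$, if
\begin{enumerate}
\item[(i)] $v(0,\cdot)\le0$;
\item[(ii)] there is $N(v)$ such that, for all $N\ge N(v)$, $1\le n\le N$ and $p\in\Delta$, some move satisfies
\begin{equation}\label{eq:sub}
v\Big(\frac nN,p\Big)\le\frac{r_i}{\sqrt N}+\sum_\pm\Big(\frac12\pm\bar\theta_i\Big)v\Big(\frac{n-1}N,p^{i,\pm}\Big)\quad\text{for all }i\in[K].
\end{equation}
\end{enumerate}
\end{Definition}

Condition (ii) says that the rescaled accumulated regret plus $v$ is a sub-martingale, whatever the player does. The move $\theta=0$ shows that $0\in\mathcal V^-$.

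\begin{Lemma}\label{lem:lower}
If $v\in\mathcal V^-$ and $N\ge N(v)$, then
\[
W_N(\sqrt Nz)\ge\sqrt N\,\big(p\cdot z+v(1,p)\big)\qquad\text{for all }z\in\R^K,\ p\in\Delta.
\]
\end{Lemma}

\begin{proof}
We show by induction on $n\le N$ that, for each $p$, there are adversaries $\pi^1,\dots,\pi^K$ for the $n$-round game such that
\begin{equation}\label{eq:bayes}
\sum_kp_k\Reg_k(\sigma,\pi^k)\ge\sqrt N\,v(n/N,p)\quad\text{for every }\sigma.
\end{equation}
For $n=0$ this is (i). For $n\ge1$, let $\pi^k$ play the $k$-th row of the move in \eqref{eq:sub}. After the player has pulled $i$ and received $\pm\frac12$, let $\pi^k$ continue as the $k$-th adversary associated with $(n-1,p^{i,\pm})$.

By conditioning on the player's seed, we may take $\sigma$ deterministic. Let $i$ be its first arm, and let $\rho_k^\pm$ be the regret relative to $k$ in the two continuations. The left side of \eqref{eq:bayes} is
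\[
\sum_kp_k\Big[\theta_{kk}-\theta_{ki}+\sum_\pm\Big(\frac12\pm\theta_{ki}\Big)\rho^\pm_k\Big]
=r_i+\sum_\pm\Big(\frac12\pm\bar\theta_i\Big)\sum_kp_k^{i,\pm}\rho_k^\pm .
\]
The induction hypothesis and \eqref{eq:sub} give \eqref{eq:bayes}. Finally take $n=N$, and bound the maximum over $k$ from below by the average with weights $p_k$.
\end{proof}

\begin{Proposition}\label{prop:max}
The class $\mathcal V^-$ is closed under finite maxima.
\end{Proposition}

\begin{proof}
At $(n/N,p)$, use the move of a function that attains the maximum there. The right side of \eqref{eq:sub} is monotone in $v$.
\end{proof}

\begin{Theorem}\label{thm:perron}\emph{(The envelope of the adversary's guarantees is a super-solution)}
The function $v^-=\sup_{v\in\mathcal V^-}v$ is a viscosity super-solution of \eqref{eq:HJB}.
\end{Theorem}

\begin{proof}
The function $v^-$ is nonnegative and lower semi-continuous. Suppose that $v^--\varphi$ has a local minimum, equal to zero, at $(t_0,p^0)$, where $t_0>0$ and $p^0\in\Delta_S^\circ$. Suppose also that
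\begin{equation}\label{eq:contra}
\varphi_t(t_0,p^0)<H(p^0,D^2\varphi(t_0,p^0)).
\end{equation}
Subtracting $|t-t_0|^4+|p-p^0|^4$ from $\varphi$, we may assume that the minimum is strict. Let $B_\rho$ denote the open ball of radius $\rho$ around $(t_0,p^0)$, relative to $[0,1]\times\Delta$.

\noindent\textbf{Step 1.} \emph{A local move.} By \eqref{eq:contra} there are $\xi^i\in\Xi_S$, with $\xi^i=0$ for $i\notin S$, such that
\[
\sum_k\big(\xi^k_k+p^0_k\alpha_k\big)>\varphi_t(t_0,p^0),\qquad\text{where }\alpha_i=2D^2\varphi(t_0,p^0)[\xi^i,\xi^i].
\]
Consider the continuous functions
\[
\Gamma_i(t,p)=\sum_k\big(\xi^k_k+p_k\alpha_k\big)-\varphi_t(t,p)+2D^2\varphi(t,p)[\xi^i,\xi^i]-\alpha_i,\qquad i\in[K].
\]
They are all positive at $(t_0,p^0)$. Choose $\rho<t_0$ so small that, on $\overline{B_\rho}$, every $\Gamma_i$ is positive, $p_k>0$ for $k\in S$, and $v^->\varphi$ except at the center.

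For $(t,p)\in B_{\rho/2}$ and $\eps=N^{-1/2}$, set
\[
\theta_{ki}=\eps\Big(\alpha_i+\frac{\xi^i_k}{p_k}\Big)\ \ (k\in S),\qquad \theta_{ki}=\eps\alpha_i\ \ (k\notin S).
\]
For large $N$ this is a move, and
\[
\bar\theta_i=\eps\alpha_i,\qquad
r_i=\eps\Big(\sum_k(\xi_k^k+p_k\alpha_k)-\alpha_i\Big),\qquad
p^{i,\pm}=p\pm\frac{\eps\,\xi^i}{\frac12\pm\eps\alpha_i}.
\]
The new posterior has mean $p$ and covariance $(4+O(\eps^2))\eps^2\,\xi^i\otimes\xi^i$. By Taylor's formula, uniformly on $B_{\rho/2}$,
\[
\eps r_i+\sum_\pm\Big(\frac12\pm\bar\theta_i\Big)\varphi(t-\eps^2,p^{i,\pm})-\varphi(t,p)=\eps^2\big(\Gamma_i(t,p)+o(1)\big).
\]
Hence, for large $N$, the function $\varphi$ satisfies \eqref{eq:sub} at every $(n/N,p)\in B_{\rho/2}$. The points on the right side of \eqref{eq:sub} then lie in $B_\rho$.

\noindent\textbf{Step 2.} \emph{Raising a sub-solution.} The set $E=\overline{B_\rho}\setminus B_{\rho/2}$ is compact, so there is $\eta>0$ with $v^->\varphi+\eta$ on $E$. Each point of $E$ has a neighborhood on which some member of $\mathcal V^-$ exceeds $\varphi+\eta$. By Proposition \ref{prop:max}, a single $v\in\mathcal V^-$ does so on all of $E$. Define
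\[
\tilde v=\max\{v,\varphi+\eta\}\ \text{ on }B_\rho,\qquad \tilde v=v\ \text{ elsewhere}.
\]
This function is continuous, and it equals $v$ at $t=0$.

We check \eqref{eq:sub} for large $N$. Where $\tilde v=v$, use the move of $v$ and the inequality $\tilde v\ge v$. Where $\tilde v>v$, the point lies in $B_{\rho/2}$ and $\tilde v=\varphi+\eta$. There we use the move of Step 1 and the inequality $\tilde v\ge\varphi+\eta$ on $B_\rho$. Thus $\tilde v\in\mathcal V^-$. This is impossible, because $\tilde v(t_0,p^0)\ge v^-(t_0,p^0)+\eta$.
\end{proof}

\begin{Remark}
The numbers $\alpha_i$ make the more informative arms pay less. This leaves the player indifferent between the arms to leading order, and it explains why $H$ contains no minimization.
\end{Remark}

Theorem \ref{thm:perron} is for fixed $K$. When $K$ grows with $T$, the arms decouple and the adversary can be written down.

\begin{Proposition}\label{prop:many}
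If $K\to\infty$ and $T/K\to\infty$, then $\liminf R(T,K)/\sqrt{KT}\ge1$.
\end{Proposition}

\begin{proof}
Fix $L>1$ and a strategy $\sigma$. Below, $o(1)$ may depend on $L$ but is uniform in $\sigma$ and in the round. Put $\eps=\sqrt{K/T}$ and $t_s=1-(s-1)/T$. Let $T'$ be the last round with $t_s\ge1/L$.

\noindent\textbf{Step 1.} \emph{The adversaries.} Each arm carries a weight $m_i$, initially $1$. In round $s$ let
\[
a_i=\frac1{2\sqrt{t_sm_i}}\quad\text{if }s\le T'\text{ and }\frac1L\le m_i\le L,\qquad a_i=0\quad\text{otherwise}.
\]
Then $a_i\le L/2$. For $k\in\{0\}\cup[K]$, the adversary $\pi^k$ pays independent rewards $\pm\frac12$, with mean $\eps a_i$ if $i=k$ and mean $-\eps a_i$ otherwise. When arm $i$ is pulled and pays $\pm\frac12$, its weight is multiplied by $(\frac12\pm\eps a_i)/(\frac12\mp\eps a_i)$. The other weights do not change. For small $\eps$ we always have $m_i\le2L$.

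The weight $m_k$ is the likelihood ratio of the player's observations under $\pi^k$ relative to $\pi^0$. Write $\E^0$ for the expectation under $\pi^0$, and let $\bar m=\frac1K\sum_km_k$. With $I=I_s$, and with the weights taken at the start of round $s$,
\[
\frac1K\sum_k\Reg_k(\sigma,\pi^k)=\eps\sum_{s\le T'}\E^0\Big[\frac1K\sum_km_ka_k+\bar m\,a_I-\frac2Km_Ia_I\Big].
\]
Under $\pi^0$ the weights are martingales. So are the products $m_jm_k$ for $j\ne k$, since only one weight changes in a round. Hence $\E^0(\bar m-1)^2\le2L/K$. As $\eps=\sqrt{KT}/T$, we obtain
\begin{equation}\label{eq:many}
\frac1{\sqrt{KT}}\cdot\frac1K\sum_k\Reg_k(\sigma,\pi^k)=\frac1T\sum_{s\le T'}\E^0\Big[\frac1K\sum_km_ka_k+a_I\Big]+o(1).
\end{equation}

\noindent\textbf{Step 2.} \emph{The sub-martingale inequality.} Let $Y_s=\frac1K\sum_k\sqrt{t_sm_k}$ at the start of round $s$. Pulling $I$ multiplies $\sqrt{m_I}$ by a factor with conditional mean $\sqrt{1-4\eps^2a_I^2}$. We have
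\[
\frac{\sqrt{t_sm_I}}K\Big(1-\sqrt{1-4\eps^2a_I^2}\Big)=(1+o(1))\frac{a_I}T,\qquad
\sqrt{t_s}-\sqrt{t_{s+1}}=\frac{1+o(1)}{2T\sqrt{t_s}}
\]
for $s\le T'$. If $1/L\le m_k\le L$, then $\sqrt{m_k}/(2\sqrt{t_s})=m_ka_k$. Otherwise $\sqrt{m_k}\le(1+m_k)/\sqrt L$. Since $\E^0m_k=1$, it follows that
\[
T\,\E^0[Y_s-Y_{s+1}]\le\E^0\Big[\frac1K\sum_km_ka_k+a_I\Big]+\frac1{\sqrt{Lt_s}}+o(1).
\]
Sum over $s\le T'$. We have $Y_1=1$, $\E^0Y_{T'+1}\le L^{-1/2}$ and $\frac1T\sum_st_s^{-1/2}\le2$. So the right side of \eqref{eq:many} is at least $1-3L^{-1/2}-o(1)$. The left side is at most $\sup_\pi\max_k\Reg_k(\sigma,\pi)/\sqrt{KT}$. Take the infimum over $\sigma$, then the lower limit, and then let $L\to\infty$.
\end{proof}

\section{Stochastic super-solutions}\label{sec:super}

The player keeps a vector $z$ of optimistic estimates of the cumulative rewards. On this side no envelope is needed, because a small correction of $\Phi$ already has the required property.

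\begin{Definition}\label{def:super}
A sequence of continuous functions $w(n,\cdot):\R^K\to\R$, $n\ge0$, is a stochastic super-solution if
\begin{enumerate}
\item[(i)] $w(0,z)\ge\max_kz_k$;
\item[(ii)] for each $n\ge1$ there are Borel maps $z\mapsto y\in\Delta$ and $(z,i,\gamma)\mapsto z'(i,\gamma)\in\R^K$, with $z'-z$ bounded, such that for all $g\in[-\frac12,\frac12]^K$
\[
\sum_iy_i\,z'(i,g_i)\ge z+g,\qquad \sum_iy_i\,w\big(n-1,z'(i,g_i)\big)\le w(n,z)+y\cdot g.
\]
The first inequality is meant coordinatewise.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:upper}
Every stochastic super-solution satisfies $W_T(z)\le w(T,z)$.
\end{Lemma}

\begin{proof}
Start from $Z_0=z$. In round $s$ use the maps for $n=T-s+1$ at the point $Z_{s-1}$. Draw $I_s$ from $y$ with fresh randomness, and set $Z_s=z'(I_s,g_s(I_s))$. Given the past and $g_s$, the arm $I_s$ has law $y$. Taking expectations in (ii) and summing gives, for every adversary and every $k$,
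\[
z_k+\E\sum_sg_s(k)\le\E Z_T(k)\le\E w(0,Z_T)\le w(T,z)+\E\sum_sg_s(I_s).\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:step}
If $y_i=\Phi_i(t,z)\ge16/t$ and $|\gamma|\le\frac12$, then
\[
y_i\Big[\Phi\Big(t,z+\frac\gamma{y_i}e_i\Big)-\Phi(t,z)\Big]\le y_i\gamma+\frac{\Phi_{ii}(t,z)}{8\Phi_i(t,z)}+\frac6t.
\]
\end{Lemma}

\begin{proof}
Use Proposition \ref{prop:Phi}(i) with $\lambda=\Phi(t,z)$. Put $d_j=\lambda-\mu_j>0$ and $d=\min_jd_j$. Then $1/y_i=1+\frac t4\sum_jd_j^{-2}$. Hence $y_i\le4d^2/t$, and in particular $d\ge2$. For $u>-d$, \eqref{eq:f} gives
\[
y_if(\lambda+u)=u-u^2b(u),\qquad b(u)=\frac{ty_i}4\sum_j\frac1{d_j^2(d_j+u)}.
\]
The number $\beta=b(0)$ satisfies $\beta\le1/d\le\frac12$ and $\Phi_{ii}=2y_i^2\beta$.

The increment $u=\Phi(t,z+\gamma e_i/y_i)-\lambda$ solves $u-u^2b(u)=\gamma$. The left side of this equation is increasing in $u$, and at $u=1$ it is at least $1-\beta\ge\gamma$. Thus $-\frac12\le\gamma\le u\le1$.

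If $u\ge0$, then $b(u)\le\beta$, so $u\le\frac12+\beta$ and
\[
u-\gamma\le\beta\Big(\frac12+\beta\Big)^2\le\frac\beta4+\frac3{2d^2}.
\]
If $u<0$, then $u^2\le\frac14$ and $b(u)\le\beta d/(d-\frac12)\le\beta+d^{-2}$, so the same bound holds. Multiply by $y_i$, and use $y_i\beta/4=\Phi_{ii}/(8\Phi_i)$ and $y_i\le4d^2/t$.
\end{proof}

\begin{Theorem}\label{thm:super}\emph{(The largest zero is a guarantee for the player)}
The functions
\[
w(n,z)=\Phi(n+K,z)+17K\sum_{t=K}^{n+K-1}\frac1t
\]
form a stochastic super-solution.
\end{Theorem}

\begin{proof}
Condition (i) holds by Proposition \ref{prop:Phi}(ii). Fix $n\ge1$ and $z$. Put $t=n-1+K$ and $\kappa=16/t$.

\noindent\textbf{Step 1.} \emph{The strategy.} Let $c$ be the lexicographically first minimizer of $\Phi(t,z+c)-\kappa\sum_kc_k$ over $[0,\frac12]^K$. It is a Borel function of $z$. Put $\tilde z=z+c$ and $y=\nabla\Phi(t,\tilde z)$. The first order conditions give
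\begin{equation}\label{eq:kkt}
y_k<\kappa\ \Rightarrow\ c_k=\tfrac12,\qquad c_k>0\ \Rightarrow\ y_k\le\kappa.
\end{equation}
Define
\[
z'(i,\gamma)=\tilde z+\frac\gamma{y_i}e_i\ \ \text{ if }y_i\ge\kappa,\qquad z'(i,\gamma)=\tilde z\ \ \text{ if }y_i<\kappa.
\]
Then $z'-z$ is bounded. The $k$-th coordinate of $\sum_iy_iz'(i,g_i)-z$ is $c_k+g_k$ if $y_k\ge\kappa$, and $\frac12$ otherwise. In both cases it is at least $g_k$.

\noindent\textbf{Step 2.} \emph{The cost of the update.} Apply Lemma \ref{lem:step} at $\tilde z$ to the arms with $y_i\ge\kappa$. For the other arms the increment is zero, while $y_ig_i\ge-8/t$ and $\Phi_{ii}\ge0$. By \eqref{eq:dual},
\begin{equation}\label{eq:space}
\sum_iy_i\Phi\big(t,z'(i,g_i)\big)\le\Phi(t,\tilde z)+\Phi_t(t,\tilde z)+y\cdot g+\frac{8K}t.
\end{equation}

\noindent\textbf{Step 3.} \emph{The gain from the passage of time.} By the definition of $V$ and Proposition \ref{prop:V}(i), (iv),
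\begin{align*}
\Phi(t+1,z)&\ge y\cdot z+\sqrt{1+1/t}\;V(t,y)\ge y\cdot z+\Big(1+\frac1{2t}-\frac1{8t^2}\Big)V(t,y)\\
&=\Phi(t,\tilde z)-y\cdot c+\Phi_t(t,\tilde z)-\frac{V(t,y)}{8t^2}.
\end{align*}
By \eqref{eq:kkt}, $y\cdot c\le8K/t$. By \eqref{eq:hK}, $V(t,y)\le\sqrt{Kt}\le t$. Combining these bounds with \eqref{eq:space} gives
\[
\sum_iy_i\Phi\big(t,z'(i,g_i)\big)\le\Phi(t+1,z)+y\cdot g+\frac{17K}t,
\]
which is the second inequality in Definition \ref{def:super}(ii).
\end{proof}

\section{Verification by comparison}\label{sec:verification}\label{sec:ver}

It remains to compare the envelope of Section \ref{sec:sub} with the explicit solution.

\begin{Lemma}\label{lem:comp}
Every viscosity super-solution $w$ of \eqref{eq:HJB} satisfies $w\ge V$ on $[0,1]\times\Delta$.
\end{Lemma}

\begin{proof}
Suppose not. For small $\delta>0$, the lower semi-continuous function $w-V+\delta t$ then has a negative minimum at some $(t_0,p_0)$. Necessarily $t_0>0$. Let $S$ be the support of $p_0$, and put
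\[
\psi(t,p)=|p|_S\,V^S\big(t,p_S/|p|_S\big).
\]
By Proposition \ref{prop:V}(ii), (iii), $\psi$ is smooth near $(t_0,p_0)$ in $\R\times\R^K$. It lies below $V$ on the simplex, and it agrees with $V$ and with $V^S$ on $\Delta_S$. Hence $w-(\psi-\delta t)$ has a local minimum at $(t_0,p_0)$. At this point
\[
\psi_t-\delta\ge H(p_0,D^2\psi)=H(p_0,D^2V^S)=V^S_t=\psi_t,
\]
a contradiction.
\end{proof}

\begin{Theorem}\label{thm:main}\emph{(The exact minimax regret)}
\begin{enumerate}
\item[(a)] For all $K\ge2$ and $T\ge1$,
\[
R(T,K)\le\frac{h_K}2\sqrt{T+K}+26K\log\Big(1+\frac TK\Big).
\]
\item[(b)] For fixed $K$ and every $z\in\R^K$,
\[
\lim_{T\to\infty}\frac{W_T(\sqrt T\,z)}{\sqrt T}=\Phi(1,z).
\]
Moreover $v^-(1,\cdot)=V(1,\cdot)$.
\item[(c)] As $T/K\to\infty$, uniformly in $K\ge2$,
\[
R(T,K)=(1+o(1))\,\frac{h_K}2\sqrt T.
\]
In particular $R(T,K)\sim\sqrt{KT}$ if, in addition, $K\to\infty$.
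\end{enumerate}
\end{Theorem}

\begin{proof}
For $t\ge2$ we have $1/t\le\frac32\cdot\frac1{t+1}$. So Lemma \ref{lem:upper} and Theorem \ref{thm:super} give
\begin{equation}\label{eq:up}
W_T(z)\le\Phi(T+K,z)+26K\log(1+T/K).
\end{equation}
Taking $z=0$ proves (a).

By Theorem \ref{thm:perron} and Lemma \ref{lem:comp}, $v^-\ge V$. Use Lemma \ref{lem:lower}, \eqref{eq:up} and the identity $\Phi(T+K,\sqrt Tz)=\sqrt T\,\Phi(1+K/T,z)$. For all $p$ and $z$ we get
\begin{multline*}
p\cdot z+V(1,p)\le p\cdot z+v^-(1,p)\le\liminf_{T\to\infty}\frac{W_T(\sqrt Tz)}{\sqrt T}\\
\le\limsup_{T\to\infty}\frac{W_T(\sqrt Tz)}{\sqrt T}\le\Phi(1,z).
\end{multline*}
For $p=\nabla\Phi(1,z)$ the two ends coincide, by Proposition \ref{prop:V}(iv). For fixed $p$, subtracting $p\cdot z$ and taking the infimum over $z$ gives $v^-(1,p)\le V(1,p)$. This proves (b).

For (c), consider any sequence of pairs $(T,K)$ with $T/K\to\infty$. By (a) and \eqref{eq:hK}, the upper limit of $2R(T,K)/(h_K\sqrt T)$ is at most $1$. For the lower limit we may pass to a subsequence along which either $K$ is constant or $K\to\infty$. In the first case use (b) with $z=0$. In the second case use Proposition \ref{prop:many} and $h_K\le2\sqrt K$. The last assertion follows from the same two bounds.
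\end{proof}

\begin{Remark}\emph{(Trade-offs between the arms)}
Let $x\in\R^K$. By (b), the player can guarantee $\Reg_k\le(x_k+o(1))\sqrt T$ for all $k$ simultaneously if and only if $\Phi(1,-x)\le0$. For two arms this means that $x_1,x_2>0$ and $x_1x_2\ge\frac14$. Lattimore \cite{Lat} studied such frontiers up to constant factors.
\end{Remark}

\begin{Remark}\label{rem:limits}\emph{(What is not proved)}
The adversaries of Section \ref{sec:sub} react to the player's past choices. For an oblivious adversary, which fixes all rewards in advance, the upper bound (a) applies, but we do not claim that it is sharp. We also do not treat the criterion $\E\max_k\sum_s(g_s(k)-g_s(I_s))$ against adaptive adversaries. Finally, the Perron argument gives no rate of convergence in the lower bound.
\end{Remark}

For a fixed number of arms, the argument reduces to the following scheme.

\medskip
\begin{center}
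\fbox{Theorem \ref{thm:perron} $+$ Theorem \ref{thm:super} $+$ Lemma \ref{lem:comp} $\ \Longrightarrow\ R(T,K)/\sqrt T\to h_K/2$}
\end{center}

\end{document}
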